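# Bondal's theorem without enhancements

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mathcal T$ be a triangulated category over a field, with a full strong exceptional sequence whose endomorphism algebra $A$ is finite-dimensional. Lorenzin proved that $\mathcal T\simeq D^b(A)$ if $\mathcal T$ admits realization functors, and asked whether any hypothesis of this kind is needed. We answer this question. With no hypothesis, there is a canonical linear equivalence $D^b(A)\to\mathcal T$ that commutes with the shift and preserves cones. It is exact whenever $A$ is derived equivalent to a smooth projective variety. It is not exact in general: over every field, we construct a triangulated category with a full strong exceptional sequence that is neither algebraic nor topological.

## 1. Introduction

Let $k$ be a field and $\mathcal T$ a $k$-linear triangulated category. Objects $E_1,\dots,E_n$ form a *full strong exceptional sequence* if they generate $\mathcal T$ as a triangulated category, $\operatorname{End}(E_i)=k$, and $\operatorname{Hom}(E_i,E_j[m])=0$ unless $m=0$ and $i\le j$. Put $E=\bigoplus E_i$ and $A=\operatorname{End}(E)$. We always assume $\dim_kA<\infty$. We write $D^b(A)=D^b(\operatorname{mod}A)=K^b(\operatorname{proj}A)$ and identify $\operatorname{add}E$ with $\operatorname{proj}A$.

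### Known results

An exact equivalence $\mathcal T\simeq D^b(A)$ is known in the following cases.

* $\mathcal T$ is the derived category of a smooth projective variety (Bondal [Bo]).
* $\mathcal T$ is algebraic (Keller [K1]; see [Or, Corollary 1.9]).
* $\mathcal T$ is topological, that is, the homotopy category of a stable $\infty$-category (Schwede–Shipley [SS]; see [Lu, §7.1]).
* $\mathcal T$ is *realized*: the heart of every bounded t-structure on every full triangulated subcategory has a realization functor. This is the main theorem of Lorenzin [Lo].

Without such a hypothesis, the known cases are hereditary. They are $n\le2$, deduced in [Lo] from Hubery's theorem on hereditary hearts [Hu], and the linear quiver $A_3$ [CO, Proposition 3.2].

Lorenzin asks whether the conclusion always holds. Triangulated categories without models are known [MSS, RV], and so are exotic pretriangulated categories [C+, DM1], but those examples do not settle the question.

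### New results

Call a distinguished triangle *elementary* if its first term is some $E_i[m]$. A *comparison functor* is an additive equivalence $\Phi\colon D^b(A)\to\mathcal T$, together with a natural isomorphism $\Phi[1]\cong[1]\Phi$, that is the identity on $\operatorname{add}E$ and sends elementary triangles to distinguished triangles.

**Theorem A.** *Let $\mathcal T$ be any $k$-linear triangulated category with a full strong exceptional sequence.*

1. *A comparison functor $\Phi$ exists. It is $k$-linear, and unique up to an isomorphism compatible with the shift.*
2. *For every distinguished triangle $(u,v,w)$ in $D^b(A)$, there is a distinguished triangle $(\Phi u,\Phi v,w')$ in $\mathcal T$.*
3. *The following are equivalent:*
   * *(a) $\Phi$ is exact;*
   * *(b) $\mathcal T$ is algebraic;*
   * *(c) $\mathcal T$ is topological;*
   * *(d) $\mathcal T$ is realized;*
   * *(e) there is an exact functor $D^b(A)\to\mathcal T$ or $\mathcal T\to D^b(A)$ that is the identity on $\operatorname{add}E$.*

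**Theorem B.** *If $D^b(A)\simeq D^b(\operatorname{coh}\mathcal X)$ as $k$-linear triangulated categories, for a smooth projective geometrically connected variety $\mathcal X$, then $\Phi$ is exact.*

So for the algebras occurring in Bondal's theorem, no hypothesis on $\mathcal T$ is needed. For example, $D^b(\mathbb P^d)$ is the only triangulated category with a full strong exceptional sequence whose algebra is Beilinson's. This was shown in [Lo] for $d=1$.

**Theorem C.** *Over every field $k$ there is a $k$-linear triangulated category with a full strong exceptional sequence, of length $2454$, that is neither algebraic, nor topological, nor realized. In particular, it is not exactly equivalent to the derived category of any algebra.*

*It has a bounded t-structure with no realization functor. It also has a bounded weight structure for which the identity of the heart $\mathcal H$ does not extend to an exact functor to $K^b(\mathcal H)$.*

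Theorem C answers Lorenzin's question negatively and shows that exactness cannot be added to Theorem A(1). It also disproves Bondarko's conjecture that a strong weight complex functor always exists [Bk, Conjecture 3.3.3]. We do not determine the smallest possible length.

Section 2 uses the lexicographic induction by which Achar–Riche [AR, §4] compare exact functors between homotopy categories; see also [Ch]. Here it is used to construct a functor when no model is given. The later sections use Heller's classification of pretriangulations [He]. Central twists of Heller's parameter are used in [C+] to violate the octahedral axiom, whereas we need a twist that preserves it. For other recent work on this axiom, see [DM2, HL].

We treat shift functors as automorphisms and write $(-)^*$ for the $k$-dual.

## 2. The comparison functor

Let $\widetilde{\mathcal T}$ be a second category with a full strong exceptional sequence and the same algebra $A$. We prove that there is a unique comparison functor $\mathcal T\to\widetilde{\mathcal T}$. This gives Theorem A(1).

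### 2.1. Cells and basic triangles

The *cells* are the objects $c_{mn+i}=E_i[m]$, for $m\in\mathbb Z$ and $1\le i\le n$. We call $m$ the degree of the cell. We have $\operatorname{Hom}(c_t,c_s)=0$ if $t>s$ or if the degrees differ.

Let $\mathcal T_{\ge s}$ be the extension closure of the $c_t$ with $t\ge s$. Then $\mathcal T=\bigcup_s\mathcal T_{\ge s}$. Since $\operatorname{Hom}(c_s,c_t[1])=0$ for $s\le t$, extensions can be reordered. Thus each object of $\mathcal T_{\ge s}$ lies in
$$\operatorname{add}c_s*\operatorname{add}c_{s+1}*\dots*\operatorname{add}c_t$$
for some $t$.

**Lemma 2.1.** *If $\operatorname{Hom}(c_t,X)=0$ for all $t<s$, then $X\in\mathcal T_{\ge s}$. In particular, $\operatorname{Hom}(X,c_t)=0$ for $t<s$.*

*Proof.* Suppose $X\in\mathcal T_{\ge t}$ with $t<s$. Take a triangle $P\to X\to Y\to P[1]$ with $P\in\operatorname{add}c_t$ and $Y\in\mathcal T_{\ge t+1}$. Its first map is zero, so $Y\cong X\oplus P[1]$. Hence there is a triangle $Y\to X\to P[2]\to Y[1]$, and $X\in\mathcal T_{\ge t+1}$. Repeat. ∎

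Put
$$W=\{X:\operatorname{Hom}(X,E[m])=0\text{ for }m>0\},$$
$$W_s=\{X\in W:\operatorname{Hom}(c_t,X)=0\text{ for }t<s\}\qquad(s\le1).$$
The subcategory $W$ contains $c_t$ for $t\le n$, and is closed under extensions and $[-1]$. Also $W=\bigcup W_s$ and $\mathcal T=\bigcup W[m]$.

We have $W_1=\operatorname{add}E$. Indeed, by Lemma 2.1 each $X\in W_1$ lies in a triangle $P\to X\to Y\to P[1]$ with $P\in\operatorname{add}E$ and $Y\in\mathcal T_{\ge n+1}$. The second map is zero, so $X$ is a summand of $P$.

Fix $s\le0$ and put $c=c_s$, so that $c[1]\in W_{s+1}$. A distinguished triangle
$$V\otimes c\xrightarrow{e}X\xrightarrow{a}Y\xrightarrow{\partial}V\otimes c[1]\tag{1}$$
is *$s$-basic* if $X\in W_s$ and $e$ induces an isomorphism $V\to\operatorname{Hom}(c,X)$. Every $X\in W_s$ has such a triangle, and the long exact sequences give $Y\in W_{s+1}$. They also show that a morphism $\partial\colon Y\to V\otimes c[1]$ with $Y\in W_{s+1}$ belongs to an $s$-basic triangle if and only if
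$$\operatorname{Hom}(c_t[1],\partial)\text{ is surjective for }t<s\text{ and zero for }t=s.\tag{2}$$

**Lemma 2.2.** *Given $s$-basic triangles for $X$ and $X_1$, a morphism $f\colon X\to X_1$ with $fe=0$ and $a_1f=0$ is zero.*

*Proof.* Write $f=e_1r$. Since $\operatorname{Hom}(c,e_1)$ is injective, $re=0$. So $r$ factors through $Y$, and $\operatorname{Hom}(Y,c)=0$ by Lemma 2.1. ∎

By descending induction on $s$, and then by shifting, we obtain:

$$\text{A natural endomorphism of }\mathrm{id}_{\mathcal T}\text{ that vanishes on all cells is zero.}\tag{3}$$

### 2.2. An equivalence $W\to\widetilde W$

**Lemma 2.3.** *The identity of $\operatorname{add}E$ extends to a $k$-linear equivalence $F\colon W\to\widetilde W$ with $Fc_t\cong\tilde c_t$ for all $t\le n$.*

*Proof.* We construct compatible equivalences $F\colon W_s\to\widetilde W_s$, together with natural isomorphisms
$$\operatorname{Hom}(c_t,-)\cong\operatorname{Hom}(\tilde c_t,F-)\quad\text{on }W_s,\qquad t\le n.\tag{4}$$
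For $s=1$ these are given. Suppose they exist on $W_{s+1}$, and let $c=c_s$. By (4) and Yoneda's lemma, $F(c[1])\cong\tilde c[1]$.

Define a category $\mathcal Q$ as follows. Its objects are the morphisms $\partial\colon Y\to V\otimes c[1]$, with $Y\in W_{s+1}$, that satisfy (2). Its morphisms $\partial\to\partial_1$ are the pairs $(v\colon V\to V_1,\ g\colon Y\to Y_1)$ with $\partial_1g=v\partial$, modulo the pairs $(0,g)$ for which $g$ factors through $\partial$.

Choose a basic triangle for each $\partial$, with $a=\mathrm{id}$ when $V=0$. By TR3 and Lemma 2.2, a pair $(v,g)$ determines a unique $f\colon X\to X_1$ with $fe=e_1v$ and $a_1f=ga$. By TR3, every $f$ arises in this way. Moreover, $f=0$ exactly when $v=0$ and $ga=0$. Hence $\mathcal Q\simeq W_s$, and the objects with $V=0$ form $W_{s+1}$. Under this equivalence,
$$\operatorname{Hom}(c_t,X)=\begin{cases}0&t<s,\\ V&t=s,\\ \ker\operatorname{Hom}(c_t,\partial)&t>s.\end{cases}$$

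By (4), $F$ preserves and reflects condition (2). It therefore induces an equivalence $\mathcal Q\simeq\widetilde{\mathcal Q}$. This extends $F$ to $W_s$, and the displayed formula extends (4).

Finally, take the union over $s$ and apply Yoneda's lemma to (4). ∎

### 2.3. Normalization and uniqueness

A *framed equivalence* is a $k$-linear equivalence $F\colon W\to\widetilde W$ with chosen identifications $Fc_t=\tilde c_t$ for $t\le n$. It is *normalized* if, for $t\le0$ and $X\in W$, it preserves all distinguished triangles $c_t\to X\to Y\to c_t[1]$.

**Lemma 2.4.**

* *(a) A framed equivalence can be normalized by rescaling the identifications for $t\le0$.*
* *(b) A normalized equivalence preserves basic triangles.*
* *(c) A normalized equivalence satisfies $F(\alpha[1])=F(\alpha)[1]$ for all morphisms $\alpha$ between cells of negative degree.*

*Proof.* Let $c=c_t$ with $t\le0$. Consider distinguished triangles (1) with $X\in W$ and $V\to\operatorname{Hom}(c,X)$ injective. For two such triangles,
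$$fe=e_1v\ \text{ and }\ ga=a_1f\quad\Longrightarrow\quad\partial_1g=v\partial.\tag{5}$$
Indeed, TR3 completes $(f,g)$ to a morphism of triangles, and injectivity forces its first component to be $v$. In particular, $\partial$ is determined by $e$ and $a$, and any $g\in\operatorname{End}(Y)$ with $ga=a$ is invertible. The same holds in $\widetilde{\mathcal T}$.

Both $Fa$ and the map from $FX$ to a cone of $Fe$ are weak cokernels of $Fe$ in $\widetilde W$. They factor through each other, and these factorizations are isomorphisms by the last observation. So there is a unique distinguished triangle $(Fe,Fa,\partial^\sharp)$. Since $F\partial\circ Fa=0$, we have
$$F\partial=\lambda\,\partial^\sharp\quad\text{for some }\lambda\in\operatorname{End}(V).$$

(a) Take $V=k$. If $e$ is zero or a split monomorphism, the triangle splits and is preserved. Otherwise $\lambda=\lambda(e)$ is a well-defined nonzero scalar.

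Applying (5) in both categories gives $\lambda(fe)=\lambda(e)$ whenever $fe\ne0$. Two nonzero nonsplit maps $e_1,e_2$ out of $c$ both factor through $(e_1,e_2)\colon c\to X_1\oplus X_2$, which is nonsplit because $\operatorname{End}(c)=k$. Hence $\lambda(e)$ does not depend on $e$. Rescaling the identification $Fc=\tilde c$ makes it $1$. Do this successively for $t=0,-1,-2,\dots$.

(b) Let $0\ne v\in V$, and let $\partial_v$ be the third map of a triangle on $ev\colon c\to X$. By TR3 and (5), there is $g$ with
$$F\partial\circ Fg=v\,F\partial_v=\partial^\sharp\circ Fg.$$
Hence $(\lambda v-v)F\partial_v=0$. So $\lambda v=v$ unless $ev$ is a split monomorphism. In other words, $\lambda$ is the identity on
$$V_0=\bigcap_{r\colon X\to c}\ker(re\colon V\to k).$$
Since $F(re)[1]\circ\partial^\sharp=0$ for every $r$, the map $\partial^\sharp$ factors through $V_0\otimes\tilde c[1]$. Thus $F\partial=\partial^\sharp$.

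(c) We may assume that $\alpha\colon c_t\to c_{t'}$ is nonzero and $t<t'$. In a triangle $(\alpha,a,\partial)$ we then have $a\neq0$. This triangle and its rotation are both preserved. So $(Fa,F\partial,-F(\alpha)[1])$ and $(Fa,F\partial,-F(\alpha[1]))$ are distinguished. Their third maps agree by (5). ∎

**Lemma 2.5.** *Let $F,G$ be normalized equivalences that agree on $\operatorname{add}E$. There is a unique natural isomorphism $\theta\colon F\to G$ that is the identity on the cells.*

*Proof.* We construct $\theta$ on $W_s$ by descending induction, subject to
$$\theta_X\circ Fx=Gx\quad\text{for all }x\colon c_t\to X,\ t\le n.\tag{6}$$
On $W_1$ take the identity.

For $X\in W_s$, choose a basic triangle (1). Its images under $F$ and $G$ are basic, and $G\partial\circ\theta_Y=F\partial$ by induction. By TR3 and Lemma 2.2, there is a unique morphism $\theta_X$ with
$$\theta_X\circ Fe=Ge,\qquad Ga\circ\theta_X=\theta_Y\circ Fa.$$
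It is an isomorphism, and it agrees with the previous one if $X\in W_{s+1}$.

For $f\colon X\to X_1$ in $W_s$, the difference $\theta_{X_1}Ff-Gf\,\theta_X$ is killed by precomposition with $Fe$ and by postcomposition with $Ga_1$. It is therefore zero by Lemma 2.2.

Condition (6) is vacuous for $t<s$ and holds by construction for $t=s$. For $t>s$ it follows from the injectivity of $\operatorname{Hom}(\tilde c_t,Ga)$.

Any $\theta$ as in the statement satisfies the two defining equations above, so it is unique. ∎

### 2.4. Proof of Theorem A(1)

Choose a normalized $F$ extending the identity of $\operatorname{add}E$. Since $W[-1]=\{X\in W:\operatorname{Hom}(X,E)=0\}$, it restricts to an equivalence $W[-1]\to\widetilde W[-1]$. Put
$$F_m=[m]F[-m]\colon W[m]\to\widetilde W[m].$$
With the shifted framing, $F_1|_W$ is normalized. By Lemma 2.4(c) it agrees with $F$ on $\operatorname{add}E$. Lemma 2.5 gives $F\cong F_1|_W$, and shifting gives $F_m\cong F_{m+1}|_{W[m]}$.

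Define $\Phi X=\varinjlim_mF_mX$ along these isomorphisms. Then $\Phi$ is a $k$-linear equivalence. The equalities $F_{m+1}(X[1])=F_m(X)[1]$ give an isomorphism $\Phi[1]\cong[1]\Phi$, which is the identity on cells. Each elementary triangle lies in some $W[m]$, so it is preserved.

Now let $\Phi'$ be any comparison functor. For $\mu\in k$, the natural endomorphism $\Phi'^{-1}(\mu\cdot\mathrm{id})-\mu\cdot\mathrm{id}$ vanishes on cells. By (3), $\Phi'$ is $k$-linear. Its shift isomorphism gives it a framing for which it is normalized on each $W[m]$. Lemma 2.5, applied to the sequences $E_i[m]$, gives unique isomorphisms $\Phi\cong\Phi'$ on each $W[m]$. By uniqueness they glue and are compatible with the shift. ∎

## 3. Heller's parameter

Let $\mathcal D$ be a Hom-finite $k$-linear triangulated category with split idempotents. The category $\operatorname{mod}\mathcal D$ of finitely presented contravariant functors is abelian, Frobenius and Krull–Schmidt. Its projective-injective objects are the objects of $\mathcal D$, and each of its objects is the image of a morphism of $\mathcal D$. Exact functors and cohomological functors on $\mathcal D$ extend to exact functors on $\operatorname{mod}\mathcal D$, and natural transformations extend as well [Fr; N2, Chapter 5].

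Let $\mathcal C$ be the stable category of $\operatorname{mod}\mathcal D$, with syzygy functor $\Omega$. Let $Z(\mathcal C)$ be the ring of natural endomorphisms of $\mathrm{id}_{\mathcal C}$ that commute with $\Omega$.

For $d\colon X\to Y$ in $\mathcal D$, with image $M$, and $g\in\operatorname{Aut}(M)$, put
$$d^g\colon X\twoheadrightarrow M\xrightarrow{g}M\hookrightarrow Y.$$
For a unit $z\in Z(\mathcal C)$, let $\triangle_z$ be the class of triangles obtained from distinguished ones by replacing one map $d$ by $d^g$, where $g$ represents $z_M$. Such automorphisms $g$ exist, because units lift along surjections of finite-dimensional algebras.

**Heller's theorem** ([He, 16.4 and 16.5]; see also [C+, §3]). *The map $z\mapsto\triangle_z$ is a bijection from $Z(\mathcal C)^\times$ to the set of classes of triangles on $(\mathcal D,[1])$ that satisfy TR1–TR3. The class $\triangle_z$ does not depend on which of the three maps is modified. A distinguished triangle $(u,v,w)$ belongs to $\triangle_z$ if and only if $z_{\operatorname{im}u}=1$.*

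**Proof of Theorem A(2) and (3).** Transport the triangles of $\mathcal T$ to $D^b(A)$ along $\Phi$. They form a class $\triangle_z$. Modifying the third map gives (2).

For (3), condition (a) implies (b) and (c). Conditions (b) and (d) are equivalent by [Lo]. Each of (b) and (c) implies (e), by the tilting theorems quoted in the introduction.

A functor as in (e) is fully faithful on the cells, so it is an equivalence by dévissage. It or its quasi-inverse is then an exact comparison functor, and uniqueness gives (a). None of these arguments requires an enhancement to be $k$-linear. ∎

**Lemma 3.1.** *Let $\mathcal D=D^b(A)$. If $\zeta\in Z(\mathcal C)$ vanishes on all quotients of cells, then $\zeta_M$ is nilpotent for every $M$.*

*Proof.* Otherwise $\zeta_M$ is invertible for some indecomposable nonprojective $M$. The same then holds for the kernel $\Omega M$ of its projective cover $X\to M$.

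Let $M'\subset M$ be the image of a map from a cell. Since $\zeta_{M'}=0$, naturality shows that the inclusion is zero in $\mathcal C$. It therefore extends to the injective hull of $M'$. This extension is a monomorphism, hence split, so $M'=0$.

The same argument applies to $\Omega M$. Hence no cell maps nontrivially to $X$. Thus $X=0$, a contradiction. ∎

**Duality.** Suppose $\mathcal D$ has a Serre functor $S$, and put $\mathbb S=S\Omega$. We use the Auslander–Reiten formula, which gives a natural perfect pairing
$$\langle-,-\rangle\colon\mathcal C(M,M')\times\mathcal C(M',\mathbb SM)\to k.\tag{7}$$
To recall its proof, $\operatorname{Hom}(X,M')^*\cong\operatorname{Hom}(M',SX)$ for $X\in\mathcal D$, since both sides are exact in $M'$ and agree on $\mathcal D$. If $X^\bullet$ is a complete resolution with $M=\operatorname{im}(X^0\to X^1)$, then $\mathcal C(M,M')$ is the homology of $\operatorname{Hom}(X^\bullet,M')$ at $X^0$. Its dual is the homology of $\operatorname{Hom}(M',SX^\bullet)$ at $SX^0$, which is $\mathcal C(M',S\Omega M)$.

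## 4. Proof of Theorem B

If $\mathcal X$ is a point, then $\mathcal C=0$ and there is nothing to prove. Assume $\dim\mathcal X\ge1$.

The triangles transported from $\mathcal T$ form a class $\triangle_{1+\zeta}$ that contains the elementary triangles. By Lemma 3.1, $\zeta$ is nilpotent on every object. So it suffices to prove the following.

**Proposition 4.1.** *Let $\mathcal D=D^b(\operatorname{coh}\mathcal X)$. If $\zeta\in Z(\mathcal C)$ is nilpotent on every object, then $\zeta=0$.*

*Proof.* Call $X\in\mathcal D$ *good* if $\zeta$ vanishes on all its quotients in $\operatorname{mod}\mathcal D$. We show that every object is good.

*Step 1: if $\operatorname{End}(B)=k$, then $B^r$ is good.*

Let $M$ be a quotient of $B^r$. We may assume that it has no nonzero projective summand. Let $g\in\operatorname{End}(M)$ represent $\zeta_M$, and let $M'\neq0$ be the image of a map $B\to M$.

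Since $\operatorname{End}(M')=k$, nilpotence gives $\zeta_{M'}=0$. Thus $g|_{M'}$ factors through a projective, and hence through a map $M'\to B^r$. If this map were nonzero, $B\to M'\to B^r$ would be a split monomorphism. Then $M'\cong B$ would be a projective summand of $M$. So $g|_{M'}=0$. These subobjects $M'$ generate $M$, so $g=0$.

*Step 2: let $a\colon X\to X'$ be such that $\operatorname{Hom}(X,a)$ is injective and $\operatorname{Hom}(SX,a)$ is surjective. If $X'$ is good, so is $X$.*

Take any $\varphi\colon X\to SX$. By Serre duality and the injectivity assumption, $\varphi=\psi a$ for some $\psi\colon X'\to SX$. Put $I=\operatorname{im}\varphi\subset J=\operatorname{im}\psi$, and let $g$ represent $\zeta_I$.

Since $\zeta_J=0$, the composite $I\xrightarrow{g}I\subset J$ factors through a projective-injective object. It therefore has the form
$$I\hookrightarrow SX\xrightarrow{h}X'\twoheadrightarrow J.$$
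By the surjectivity assumption, $h=ah'$ for some $h'\colon SX\to X$. So $g$ factors through $X$, and $\zeta_I=0$.

Now let $M$ be a quotient of $X$, so that $\mathbb SM\subset SX$. Any $\bar\varphi\colon M\to\mathbb SM$ factors through an image $I$ as above. Hence $\bar\varphi\zeta_M=0$, and
$$\langle\zeta_M,\bar\varphi\rangle=\langle\mathrm{id}_M,\bar\varphi\zeta_M\rangle=0.$$
By (7), $\zeta_M=0$.

*Step 3.* Let $K$ be a subsheaf of $\mathcal O(-m)^r$. The inclusion satisfies the hypotheses of Step 2, because $\operatorname{Hom}(SK,\mathcal O(-m))=0$ for degree reasons. By Step 1, $K$ and all its shifts are good.

Let $X$ have cohomology in degrees $[-b,0]$. For $m\gg0$ there is a map $P=\mathcal O(-m)^r\to X$ that is surjective on $\mathcal H^0$. The complex $SX$ lies in degrees $\le-1$, so for $m\gg0$ we also have
$$\operatorname{Hom}(X,P)=\operatorname{Hom}(\mathcal H^0X,P)=0,\qquad \operatorname{Hom}(SX,P[1])=\operatorname{Hom}(\mathcal H^{-1}SX,P)=0.$$
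Thus Step 2 applies to the map from $X$ to the cone $X'$ of $P\to X$. If $b=0$, then $X'=K[1]$ with $K\subset P$. If $b>0$, then $X'$ has cohomology in $[-b,-1]$. The same reasoning applies to shifts, so induction on $b$ finishes the proof. ∎

## 5. Twists that satisfy the octahedral axiom

Let $\mathcal D$ be as in Section 3, with a Serre functor. Call $\zeta\in Z(\mathcal C)$ *liftable* if every short exact sequence $0\to M_0\to M_1\to M_2\to0$ in $\operatorname{mod}\mathcal D$ has an endomorphism representing $(\zeta_{M_0},\zeta_{M_1},\zeta_{M_2})$.

**Proposition 5.1.** *If $\zeta$ is liftable and $z=1+\zeta$ is invertible, then $\triangle_z$ satisfies the octahedral axiom.*

*Proof.* Fix a short exact sequence. The image of its endomorphism algebra in $\prod_i\mathcal C(M_i,M_i)$ is a finite-dimensional subalgebra containing $(z_{M_i})_i$. This element is a unit of that subalgebra, so it lifts to an *automorphism* of the sequence.

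Given TR1–TR3, the octahedral axiom is equivalent to the following statement: every commutative square between the first maps of two distinguished triangles extends to a morphism of triangles whose mapping cone is distinguished [N1, Theorem 1.8; N2, 1.4.6 and 1.4.7]. It suffices to check this for one choice of triangles on the two maps.

Let $(f,g)\colon u_1\to u_2$ be a commutative square. In the original triangulation, choose triangles $(u_i,v_i,w_i)$ and a completion $h$ whose cone
$$d_0=\begin{pmatrix}-v_1&0\\ g&u_2\end{pmatrix},\quad d_1=\begin{pmatrix}-w_1&0\\ h&v_2\end{pmatrix},\quad d_2=\begin{pmatrix}-u_1[1]&0\\ f[1]&w_2\end{pmatrix}$$
is distinguished. The three triangles give a short exact sequence of acyclic complexes in $\operatorname{mod}\mathcal D$, and hence an exact sequence
$$0\to\operatorname{im}v_2\to\operatorname{im}d_1\to\operatorname{im}w_1\to0.$$
Choose an automorphism $(b',b,b'')$ of this sequence representing $z$. Then
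$$d_1^{\,b}=\begin{pmatrix}-w_1^{b''}&0\\ h'&v_2^{b'}\end{pmatrix}$$
for some $h'$, and $(d_0,d_1^{\,b},d_2)\in\triangle_z$. Its consecutive composites vanish, so $(f,g,h')$ is a morphism
$$(u_1,v_1,w_1^{b''})\longrightarrow(u_2,v_2^{b'},w_2).$$
Both triangles belong to $\triangle_z$, and so does the mapping cone $(d_0,d_1^{\,b},d_2)$. ∎

We construct liftable elements from traces. Let $\mathcal Y$ be a $k$-linear abelian category with an exact $k$-linear endofunctor $L$. An *additive trace* assigns a scalar $\chi(\varphi)$ to each morphism $\varphi\colon F\to LF$, subject to three conditions.

* **(T1)** For fixed $F$, $\chi$ is linear.
* **(T2)** $\chi(gf)=\chi(Lf\circ g)$ for $f\colon F\to F'$ and $g\colon F'\to LF$.
* **(T3)** $\chi$ is additive on short exact sequences of pairs $(F,\varphi)$.

Suppose we are also given a $k$-linear homological functor $H\colon\mathcal C\to\mathcal Y$ and a natural transformation $\kappa\colon H\mathbb S\to LH$. Assume that, for each $M$, we have $H\Omega^jM=0$ for $|j|\gg0$.

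Using (7), define $\zeta^0_M\in\mathcal C(M,M)$ by
$$\langle\zeta^0_M,\varphi\rangle=\chi(\kappa\circ H\varphi)\qquad(\varphi\colon M\to\mathbb SM).$$
By (T2), $\zeta^0$ is natural. It vanishes on $M$ if $HM=0$. So the finite sums
$$\zeta_M=\sum_{j\in\mathbb Z}\Omega^{-j}\big(\zeta^0_{\Omega^jM}\big)\tag{8}$$
define an element of $Z(\mathcal C)$.

**Proposition 5.2.** *The element $\zeta$ of (8) is liftable.*

*Proof.* A short exact sequence gives a long sequence $d_j\colon M_j\to M_{j+1}$ in $\mathcal C$, with $M_{j-3}=\Omega M_j$ and $d_{j-3}=\Omega d_j$. Its image under $H$ is bounded and exact. We claim that there are $r_j\colon M_{j+1}\to M_j$, with $r_{j-3}=\Omega r_j$, such that
$$\zeta_{M_j}=r_jd_j+d_{j-1}r_{j-1}.\tag{9}$$

Let $(\lambda_0,\lambda_1,\lambda_2)$ be a linear form on $\bigoplus_{j=0}^2\mathcal C(M_j,M_j)$ that kills all possible right-hand sides of (9). It suffices to show that it kills $\zeta$.

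Extend the $\lambda_j$ to all $j$ by $\lambda_{j-3}(\Omega f)=\lambda_j(f)$, and write $\lambda_j=\langle-,\varphi_j\rangle$. For every $r\colon M_{j+1}\to M_j$ we have $\lambda_j(rd_j)+\lambda_{j+1}(d_jr)=0$. By (7), this says
$$\mathbb Sd_j\circ\varphi_j+\varphi_{j+1}\circ d_j=0.$$
So the maps $\psi_j=(-1)^j\kappa\circ H\varphi_j$ form a chain map $HM_\bullet\to LHM_\bullet$. By (8), (T1) and (T3),
$$\sum_{j=0}^2\lambda_j(\zeta_{M_j})=\sum_{j\in\mathbb Z}\langle\zeta^0_{M_j},\varphi_j\rangle=\sum_{j\in\mathbb Z}(-1)^j\chi(\psi_j)=0.$$
This proves (9).

Choose representatives of the $r_j$ in $\operatorname{mod}\mathcal D$. The triples $(r_0d_0,d_0r_0,0)$ and $(0,r_1d_1,d_1r_1)$ are endomorphisms of the short exact sequence.

For the remaining term, take an exact sequence $0\to\Omega M_2\to P\to M_2\to0$ with $P$ projective. It maps to our sequence by a morphism $(d_{-1},\pi,1)$. Since $P$ is injective, $r_{-1}\colon M_0\to\Omega M_2$ extends to a morphism of sequences $(r_{-1},\rho,\rho')$ in the other direction. One composite shows that $\Omega\rho'=r_{-1}d_{-1}$ in $\mathcal C$. The other composite is $(d_{-1}r_{-1},\pi\rho,\rho')$, which therefore represents $(d_{-1}r_{-1},0,r_2d_2)$.

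The sum of these three endomorphisms represents $\zeta$. ∎

## 6. The counterexample

We first construct a trace, a homological functor and a periodic triangle, using a functor $N$ in place of the Serre functor. We then transfer them to the Serre functor of an algebra $\Lambda$ that is *directed*, meaning that its indecomposable projectives can be ordered to form an exceptional sequence. Such a sequence is full and strong in $D^b(\Lambda)$.

### 6.1. An additive trace

Grade $k[x_1,x_2]$ by $\deg x_1=150$ and $\deg x_2=259$. These weights are coprime, with sum $409$. Let $\mathcal Y$ be the category of finitely generated graded modules modulo finite-dimensional ones, that is, of coherent sheaves on the stack $\mathbb P(150,259)$.

We use the following standard facts [AKO, §2]. The objects $\mathcal O,\dots,\mathcal O(408)$ generate $D^b(\mathcal Y)$, and
$$\operatorname{Hom}(\mathcal O,\mathcal O(d))=k[x_1,x_2]_d,\qquad\operatorname{Ext}^1(\mathcal O,\mathcal O(d))=\big(k[x_1,x_2]_{-d-409}\big)^*,$$
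with no higher extensions. Put $LF=F(-1)$.

Let $\xi=x_1^{259}/x_2^{150}$ and $\mathfrak o=k[\xi]_{(\xi-1)}$. The stalk
$$F_q=F[(x_1x_2)^{-1}]_0\otimes_{k[\xi^{\pm1}]}\mathfrak o$$
is an exact functor to finitely generated $\mathfrak o$-modules. A fixed Laurent monomial of degree $1$ identifies $(LF)_q$ with $F_q$.

The object $\mathcal O_q=k[x_1,x_2]/(x_1^{259}-x_2^{150})$ has stalk $k$. In large degrees it agrees with a polynomial ring in one variable of degree $1$, so $L\mathcal O_q\cong\mathcal O_q$.

For $\varphi\colon F\to LF$, define
$$\chi(\varphi)=\operatorname{tr}_k\big(\varphi_q\text{ on the torsion submodule of }F_q\big).$$

**Lemma 6.1.** *$\chi$ is an additive trace.*

*Proof.* Conditions (T1) and (T2) are clear.

The torsion-free quotient $\bar F$ of $F$ is both a quotient and a subobject of finite sums of objects $\mathcal O(d)$. So $\operatorname{Hom}(\bar F,L^m\bar F)=0$ for $m\gg0$. Hence $\varphi_q$ is nilpotent modulo torsion.

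Let $K$ be the fraction field of $\mathfrak o$. A short exact sequence $0\to F'\to F\to F''\to0$ of pairs gives an equivariant exact sequence
$$0\to\operatorname{tors}F'_q\to\operatorname{tors}F_q\to\operatorname{tors}F''_q\to F'_q\otimes_{\mathfrak o}K/\mathfrak o.$$
The endomorphism of the last term is nilpotent, so it has trace zero on the image of the last map. This gives (T3). ∎

### 6.2. The rotation functor

Let $\overline{\mathcal D}$ be the bounded derived category of the abelian category of arrows in $\mathcal Y$. Its objects are morphisms of complexes $f\colon F_0\to F_1$. Define exact endofunctors
$$R(f)=(F_1\to\operatorname{Cone}f),\qquad N=RL.$$
Define functors $\overline{\mathcal D}\to\mathcal Y$ by
$$\Psi(f)=\operatorname{im}\mathcal H^0(f),\qquad\Theta(f)=\mathcal H^0(F_1).$$
There is a natural exact sequence $0\to\Psi\to\Theta\to\Psi R\to0$.

Extend these functors right exactly to $\operatorname{mod}\overline{\mathcal D}$, and let $\bar H=\mathbf L_1\Psi$ be the first left derived functor of $\Psi$. It is half exact and kills projectives, so it is homological on the stable category. The complete resolution of any $M$ is the long sequence of a triangle of bounded complexes. Hence $\bar H\Omega^jM=0$ for $|j|\gg0$.

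Since $\Theta$ is cohomological, its higher derived functors vanish. Thus $\mathbf L_2(\Psi R)\cong\mathbf L_1\Psi$, that is, $\bar HR\Omega\cong\bar H$. As $\Psi$ and $R$ commute with $L$, we get a natural isomorphism
$$\bar HN\Omega\cong L\bar H.\tag{10}$$

In the derived category of arrows of finite-dimensional vector spaces, put
$$U_0=(0\to k),\quad U_1=(k\xrightarrow{=}k),\quad U_2=(k\to0),\quad U_{l+3}=U_l[1].$$
Then $RU_l\cong U_{l+1}$, and $\cdots\to U_l\to U_{l+1}\to\cdots$ is the long sequence of a triangle. The space $\operatorname{Hom}(U_l,U_{l'})$ is $k$ if $l'-l\in\{0,1\}$, and zero otherwise. Any two consecutive $U_l$ generate.

Let $B_l\in\operatorname{mod}\overline{\mathcal D}$ be the image of $U_l\otimes\mathcal O_q\to U_{l+1}\otimes\mathcal O_q$. The object $\Psi(U_l\otimes\mathcal O_q)$ is $\mathcal O_q$ for $l=1$, and zero otherwise. Consequently
$$\Omega B_l\cong B_{l-1},\qquad NB_l\cong B_{l+1},\qquad\bar HB_l=\begin{cases}\mathcal O_q&l=2,\\0&l\ne2.\end{cases}\tag{11}$$

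### 6.3. A tilting object

The degrees $d\le408$ in which $k[x_1,x_2]$ is nonzero form the set
$$\Sigma=\{0,150,259,300\}.$$
For these four values we have $30d\equiv\epsilon(d)\pmod{409}$, where $\epsilon(d)=0,1,-1,2$ respectively. In each case,
$$0\le\frac d{409}\pm\frac{|\epsilon(d)|}{10}\le1.\tag{12}$$

Let $\gamma\colon\mathbb R\to\mathbb R$ be the continuous $409$-periodic function that equals $t/10$ on $[-30,70]$ and is affine on $[70,379]$. Its slopes are $1/10$ and $-10/309$. For $0\le j\le408$, put
$$h(j)=\gamma(30j)+\frac j{409},\qquad\ell(j)=\lfloor h(j)\rfloor.$$

Let $I$ be the set of the $818$ pairs $\alpha=(j,l)$ with $0\le j\le408$ and $l\in\{\ell(j),\ell(j)+1\}$. Put
$$G_\alpha=U_l\otimes\mathcal O(j),\qquad\operatorname{pos}(\alpha)=30j\in\mathbb Z/409.$$
Write $(j,l)\preceq(j',l')$ if $j'-j\in\Sigma$ and $(j,l)\le(j',l')$ lexicographically. This is a partial order. Reading intervals modulo $409$, we have
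$$\alpha\preceq\beta\ \Longrightarrow\ \operatorname{pos}(\beta)-\operatorname{pos}(\alpha)\in[-1,2].\tag{13}$$

**Lemma 6.2.** *In lexicographic order, the $G_\alpha$ form a full strong exceptional sequence in $\overline{\mathcal D}$. If $\operatorname{Hom}(G_\alpha,G_\beta)\ne0$, then $\alpha\preceq\beta$.*

*Proof.* They generate, because consecutive $U_l$ generate and the $\mathcal O(j)$ generate.

Let $\alpha=(j,l)$ and $\beta=(j',l')$. By the Künneth formula, $\operatorname{Hom}(G_\alpha[m],G_\beta)\neq0$ requires $j'-j\in\Sigma$ and $l'-l-3m\in\{0,1\}$. In that case (12) gives $0\le h(j')-h(j)\le1$. So $\ell(j')-\ell(j)\in\{0,1\}$ and $l'-l\in[-1,2]$. This forces $m=0$ and $\alpha\preceq\beta$. Finally, $\operatorname{End}(G_\alpha)=k$. ∎

Let $\Gamma=\operatorname{End}(\bigoplus G_\alpha)$, with idempotents $e_\alpha$ such that $e_\beta\Gamma e_\alpha=\operatorname{Hom}(G_\alpha,G_\beta)$. Since $\overline{\mathcal D}$ is algebraic, we may identify it with $D^b(\Gamma)$.

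The functor $N$ is induced by a dg functor on complexes that preserves quasi-isomorphisms. By derived Morita theory [K1, K2], $N\cong-\otimes^{\mathbf L}_\Gamma N_\bullet$ for a chain complex of bimodules $N_\bullet$ with
$$e_\beta H_m(N_\bullet)e_\alpha=\operatorname{Hom}(G_\alpha[m],NG_\beta).$$

**Lemma 6.3.** *The homology of $N_\bullet$ lies in degrees $0,1,2$. If $\operatorname{pos}(\alpha)\in[0,40]$, then $H_0(N_\bullet)e_\alpha=0$.*

*Proof.* Let $\alpha=(j,l)$ and $\beta=(j',l')$, so that $NG_\beta=U_{l'+1}\otimes\mathcal O(j'-1)$. Put $d=j'-1-j$ and $\delta=\ell(j')-\ell(j)$. Then $l'+1-l\in[\delta,\delta+2]$. Suppose that $\operatorname{Hom}(G_\alpha[m],NG_\beta)\ne0$. There are two cases.

*Case $d=-409$.* Here $j=408$ and $j'=0$, and the contribution comes from $\operatorname{Ext}^1$ in $\mathcal Y$. So $l'+1-l-3(m+1)\in\{0,1\}$. As $\ell(0)=0$ and $\ell(408)=-3$, we get $\delta=3$ and $m=0$. In this case $\operatorname{pos}(\alpha)=379$.

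*Case $d\in\Sigma$.* Here $l'+1-l-3m\in\{0,1\}$, so
$$\delta-1\le3m\le\delta+2.$$
With $t=30j$, we have
$$h(j')-h(j)=\gamma(t+30+\epsilon(d))-\gamma(t)+\frac{d+1}{409}.$$
This is at most $3.2+301/409<4$. By (12) it is at least $\gamma(t+30)-\gamma(t)$, which is at least $-300/309>-1$. Hence $-1\le\delta\le4$ and $0\le m\le2$.

If $\operatorname{pos}(\alpha)\in[0,40]$, then $\gamma(t+30)-\gamma(t)=3$. So $\delta\ge3$ and $m\ge1$. ∎

Take a minimal projective bimodule resolution and truncate it. We may thus assume that $N_\bullet=(N_2\to N_1\to N_0)$ is finite-dimensional and that $N_0$ is the projective cover of $H_0(N_\bullet)$.

**Lemma 6.4.** *There is a total order on $I$ that refines $\preceq$ and satisfies $\beta<\alpha$ whenever $e_\beta N_0e_\alpha\neq0$.*

*Proof.* The bimodule $N_0$ is a sum of bimodules $\Gamma e_{\beta_0}\otimes e_{\alpha_0}\Gamma$ with $e_{\beta_0}H_0(N_\bullet)e_{\alpha_0}\ne0$. By Lemma 6.3 and its proof, such a pair satisfies
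$$\operatorname{pos}(\beta_0)-\operatorname{pos}(\alpha_0)\in[29,32],\qquad\operatorname{pos}(\alpha_0)\notin[0,40].$$
If $e_\beta N_0e_\alpha\neq0$, then $\alpha\preceq\alpha_0$ and $\beta_0\preceq\beta$ for one such pair. By (13),
$$\operatorname{pos}(\beta)-\operatorname{pos}(\alpha)\in[27,36],\qquad\operatorname{pos}(\alpha)\notin[1,38].\tag{14}$$

It suffices to show that the required inequalities contain no cycle. A cycle would give a periodic sequence $(\alpha_r,\beta_r)$ with $e_{\beta_r}N_0e_{\alpha_r}\ne0$ and $\alpha_r\preceq\beta_{r+1}$. By (13) and (14),
$$\operatorname{pos}(\alpha_{r+1})-\operatorname{pos}(\alpha_r)\in[-37,-25].$$
These positions travel around $\mathbb Z/409$ in one direction, in steps of length at most $37$. They must therefore meet $[1,38]$, contradicting (14). ∎

In particular $e_\alpha N_0e_\alpha=0$, so
$$\operatorname{Hom}(G_\alpha,NG_\alpha)=0\quad\text{for all }\alpha.\tag{15}$$

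### 6.4. The algebra $\Lambda$

**Proposition 6.5.** *There are a directed algebra $\Lambda$ with $2454$ simple modules, exact $k$-linear functors*
$$p\colon D^b(\Lambda)\to\overline{\mathcal D},\qquad i\colon\overline{\mathcal D}\to D^b(\Lambda),$$
*and natural transformations $\sigma\colon pS\to Np$ and $\rho\colon iN\to Si$, where $S$ is the Serre functor of $D^b(\Lambda)$, such that:*

* *$pi\cong\mathrm{id}$;*
* *$\sigma i\circ p\rho$ is invertible;*
* *$p$ sends each indecomposable projective to zero or to some $G_\alpha$.*

*Proof.* We first replace the complex $N_\bullet$ by a bimodule, and then form a trivial extension.

*Step 1.* Let $Q$ be the five-dimensional algebra with orthogonal idempotents $f_0,f_1,f_2$ of sum $1$, and elements $d_r\in f_{r-1}Qf_r$ for $r=1,2$, with $d_1d_2=0$. Left $Q$-modules are chain complexes in degrees $0,1,2$.

Put $\Gamma'=\Gamma\otimes Q$, and let $\Gamma'\to\Gamma$ be the quotient that kills $f_1$ and $f_2$. Let $i_0$ be restriction along this map, with left adjoint $p_0=-\otimes^{\mathbf L}_{\Gamma'}\Gamma$.

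The sum $N^\flat=N_0\oplus N_1\oplus N_2$ is a $(\Gamma',\Gamma)$-bimodule, with $d_r$ acting by the differential. Through the quotient map it is also a $\Gamma'$-bimodule. Let $N'=-\otimes^{\mathbf L}_{\Gamma'}N^\flat$ be the resulting endofunctor of $D^b(\Gamma')$.

The simple right $Q$-module at $0$ has the projective resolution $f_2Q\to f_1Q\to f_0Q$. Hence, as complexes of $\Gamma$-bimodules,
$$\Gamma\otimes^{\mathbf L}_{\Gamma'}\Gamma\cong\Gamma,\qquad\Gamma\otimes^{\mathbf L}_{\Gamma'}N^\flat\cong N_\bullet.$$
So $p_0i_0\cong\mathrm{id}$ and $N'i_0\cong i_0N$. The unit $\mathrm{id}\to i_0p_0$ gives a natural transformation
$$\sigma_0\colon p_0N'\to p_0N'i_0p_0\cong Np_0,$$
which is invertible on the image of $i_0$.

*Step 2.* Let $\Lambda=\Gamma'\ltimes(N^\flat)^*$ be the trivial square-zero extension. Its indecomposable projectives are $P_{\alpha,r}=(e_\alpha\otimes f_r)\Lambda$. There are $3\cdot818=2454$ of them. Order them first by decreasing $r$, and then by the order of Lemma 6.4.

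All radical morphisms coming from $\Gamma'$ increase this order. The other morphisms are given by the spaces
$$(e_\beta N_re_\alpha)^*\subset\operatorname{Hom}(P_{\beta,r},P_{\alpha,0}).$$
They increase the order as well. This is clear for $r>0$, and it is Lemma 6.4 for $r=0$. So $\Lambda$ is directed. All three algebras $\Gamma,\Gamma',\Lambda$ have finite global dimension.

Put $i_1=-\otimes^{\mathbf L}_{\Gamma'}\Lambda$ and $p_1=-\otimes^{\mathbf L}_\Lambda\Gamma'$, so that $p_1i_1\cong\mathrm{id}$. The Serre functor is $S=-\otimes^{\mathbf L}_\Lambda\Lambda^*$.

Dualizing the inclusion of the square-zero ideal gives a map of $\Lambda$-bimodules $\Lambda^*\to N^\flat$. It has a section as a map of $\Gamma'$-bimodules. By adjunction, the map and its section induce
$$\sigma_1\colon p_1S\to N'p_1,\qquad\rho_1\colon i_1N'\to Si_1.$$
Since the composite $N^\flat\to\Lambda^*\to N^\flat$ is the identity, $\sigma_1i_1\circ p_1\rho_1$ is the identity of $N'$ under $p_1i_1\cong\mathrm{id}$.

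Now take $p=p_0p_1$ and $i=i_1i_0$. Put $\sigma=\sigma_0p_1\circ p_0\sigma_1$, and let $\rho$ be $\rho_1i_0$ composed with $i_1i_0N\cong i_1N'i_0$. The first two properties follow from the two steps. Finally, $pP_{\alpha,0}=G_\alpha$, and $pP_{\alpha,r}=0$ for $r>0$. ∎

### 6.5. Proof of Theorem C

Let $\mathcal D=D^b(\Lambda)$, and extend $p,i,\sigma,\rho$ to the module categories. Put $H=\bar Hp$. Using (10), define
$$\kappa\colon H\mathbb S=\bar HpS\Omega\xrightarrow{\ \sigma\ }\bar HN\Omega p\cong LH.$$
By Lemma 6.1 and Proposition 5.2, formula (8) gives a liftable element $\zeta\in Z(\mathcal C)$.

*The element $\zeta$ vanishes on quotients of cells.* Let $M$ be a quotient of a cell $c$. Then $pM$ is a quotient of $pc$, and $N\Omega pM$ is a subobject of $Npc$. By (15) and Proposition 6.5, $\operatorname{Hom}(pc,Npc)=0$. So there is no nonzero map $pM\to N\Omega pM$.

In the stable category the same then holds with $\Omega^jM$ in place of $M$, since $p$ and $N$ commute with $\Omega$. Hence $\kappa\circ H\varphi=0$ for every $\varphi\colon\Omega^jM\to\mathbb S\Omega^jM$. All terms of (8) vanish, so $\zeta_M=0$.

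*The element $\zeta$ is nonzero.* Take $M=iB_2$. By (11), $HM=\mathcal O_q$ and $H\Omega^jM=0$ for $j\ne0$. So $\zeta_M=\zeta^0_M$.

Choose an isomorphism $B_2\to NB_1$, and let $\varphi$ be the composite
$$M=iB_2\longrightarrow iNB_1\xrightarrow{\ \rho\ }SiB_1=\mathbb SM.$$
By Proposition 6.5, $\sigma\circ p\varphi$ is invertible. Therefore $\kappa\circ H\varphi\colon\mathcal O_q\to L\mathcal O_q$ is an isomorphism. The stalk of $\mathcal O_q$ is $k$, so
$$\langle\zeta_M,\varphi\rangle=\chi(\kappa\circ H\varphi)\ne0.$$

*The new triangulation.* By Lemma 3.1, $z=1+\zeta$ is invertible. By Heller's theorem and Proposition 5.1,
$$\mathcal T=(\mathcal D,[1],\triangle_z)$$
is a triangulated category.

Its distinguished triangles have the same triples of objects as those of $\mathcal D$. So the $P_{\alpha,r}$ still form a full strong exceptional sequence, with endomorphism algebra $\Lambda$. For the same reason, the standard t-structure with heart $\operatorname{mod}\Lambda$, and the standard weight structure with heart $\operatorname{proj}\Lambda$, are a bounded t-structure and a bounded weight structure on $\mathcal T$.

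Since $\zeta$ vanishes on quotients of cells, the identity functor $D^b(\Lambda)\to\mathcal T$ is a comparison functor. Since $\zeta\neq0$, it is not exact. Thus all the conditions of Theorem A(3) fail, and $\mathcal T$ is neither algebraic, nor topological, nor realized.

The failure of condition (e) also rules out a realization functor $D^b(\operatorname{mod}\Lambda)\to\mathcal T$, and an exact functor $\mathcal T\to K^b(\operatorname{proj}\Lambda)$ that is the identity on $\operatorname{proj}\Lambda$. ∎

## References

[AR] P. Achar, S. Riche, *Koszul duality and semisimplicity of Frobenius*, Ann. Inst. Fourier 63 (2013); arXiv:1102.2820.

[AKO] D. Auroux, L. Katzarkov, D. Orlov, *Mirror symmetry for weighted projective planes and their noncommutative deformations*, Ann. of Math. 167 (2008).

[Bo] A. Bondal, *Representations of associative algebras and coherent sheaves*, Math. USSR-Izv. 34 (1990).

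[Bk] M. Bondarko, *Weight structures vs. t-structures; weight filtrations, spectral sequences, and complexes (for motives and in general)*, J. K-Theory 6 (2010).

[CO] A. Canonaco, M. Ornaghi, *New examples of non-Fourier-Mukai exact functors via non-isomorphic octahedra*, arXiv:2601.21559.

[Ch] X.-W. Chen, *A note on standard equivalences*, arXiv:1504.06013.

[C+] X.-W. Chen, S. O. Ivanov, J. Liu, X.-S. Lu, V. Sosnilo, C. Zhang, *Pretriangulated categories failing (TR4)*, arXiv:2608.09777.

[DM1] J. Díaz Cabrera, F. Muro, *An exotic finite pretriangulated category over any algebraically closed field*, arXiv:2608.15203.

[DM2] J. Díaz Cabrera, F. Muro, *A cohomology operation encoding the octahedral axiom*, arXiv:2610.35232.

[Fr] P. Freyd, *Stable homotopy*, Proc. Conf. Categorical Algebra (La Jolla, 1965), Springer, 1966.

[HL] P. He, B. Le, *From pre-triangulation to triangulation: obstructions and exact lifting*, arXiv:2609.08684.

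[He] A. Heller, *Stable homotopy categories*, Bull. Amer. Math. Soc. 74 (1968).

[Hu] A. Hubery, *Characterising the bounded derived category of an hereditary abelian category*, arXiv:1612.06674.

[K1] B. Keller, *Deriving DG categories*, Ann. Sci. École Norm. Sup. 27 (1994).

[K2] B. Keller, *On differential graded categories*, Proc. ICM Madrid 2006, vol. II.

[Lo] A. Lorenzin, *Compatibility of t-structures in a semiorthogonal decomposition*, arXiv:2011.01702.

[Lu] J. Lurie, *Higher Algebra*, 2017.

[MSS] F. Muro, S. Schwede, N. Strickland, *Triangulated categories without models*, Invent. Math. 170 (2007).

[N1] A. Neeman, *Some new axioms for triangulated categories*, J. Algebra 139 (1991).

[N2] A. Neeman, *Triangulated Categories*, Ann. of Math. Studies 148, 2001.

[Or] D. Orlov, *Smooth and proper noncommutative schemes and gluing of DG categories*, Adv. Math. 302 (2016).

[RV] A. Rizzardo, M. Van den Bergh, *A k-linear triangulated category without a model*, Ann. of Math. 191 (2020).

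[SS] S. Schwede, B. Shipley, *Stable model categories are categories of modules*, Topology 42 (2003).
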